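# Monodromy and transcendence of the $p$-adic Teichmüller uniformization

Claude

*Autonomous unpublished manuscript*

**Abstract.** Mochizuki's $p$-adic Teichmüller theory equips the moduli stack of ordinary nilpotent indigenous bundles with a canonical Frobenius lifting $\Phi$ and a canonical indigenous bundle $\sigma$. We study them for $p\ge 7$ on every component that reaches a totally degenerate curve. We first prove the hyperbolic analogue of Igusa's theorem: the local system attached to $\Phi$ has monodromy group $\mathrm{GL}_{3g-3+r}(\mathbb Z_p)$. We then show that, in contrast with Serre–Tate theory, $\Phi$ is neither algebraic nor overconvergent, and that the accessory parameters of $\sigma$ are algebraically independent over the overconvergent functions. Finally, for proper curves, Wakabayashi's symplectic identity and its derivatives account for all algebraic differential equations satisfied by $\sigma$.

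## Introduction

This paper concerns the global nature of the $p$-adic Teichmüller uniformization of S. Mochizuki [Mz]. We ask how large its monodromy is, and which equations it satisfies.

For its model, Serre–Tate theory, the answers are classical. The $p$-adic monodromy of the ordinary locus is the full linear group, by Igusa [Ig], Faltings–Chai [FC] and Ekedahl [Ek]. The canonical Frobenius lifting is a branch of a Hecke correspondence. On modular curves it satisfies the modular equation and overconverges into the supersingular discs [Dw], [Ka]. The unit-root splitting, represented by $E_2$, is not overconvergent [CGJ], but it satisfies Ramanujan's differential equation.

Let $\mathcal M$ be the moduli stack of hyperbolic curves of type $(g,r)$, of dimension $n=3g-3+r\ge1$. Let $\mathcal S\to\mathcal M$ be the affine bundle of indigenous bundles, that is, of projective structures. Mochizuki constructed a $p$-adic formal stack $\widehat{\mathcal N}^{\rm ord}$, étale over $\mathcal M$, with a canonical Frobenius lifting $\Phi$ and a canonical section $\sigma$ of $\mathcal S$. The $1$-forms $\alpha$ with $\Phi^*\alpha=p\alpha$ form an étale $\mathbb Z_p$-local system $\mathbb L$ of rank $n$. They are the logarithmic differentials of the canonical coordinates.

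We call a geometric component of the ordinary locus **principal** if it extends, within the ordinary locus of stable curves, to a totally degenerate curve. These are the components produced by Mochizuki's existence proof. Each of them dominates $\mathcal M$.

**Theorem A.** *If $p\ge7$, the geometric monodromy group of $\mathbb L$ on every principal component is $\mathrm{GL}_n(\mathbb Z_p)$.*

Thus the Igusa tower of bases of $\mathbb L/p^j\mathbb L$ is irreducible. The statement fails for $p=3$ and $p=5$ (Remark 2.3.3).

Choose algebraic coordinates $m_1,\dots,m_n$ on $\mathcal M$ and a local algebraic section $\sigma_0$ of $\mathcal S$. Write
$$\sigma=\sigma_0+\sum_i x_i\,dm_i .$$
The $x_i$ are the $p$-adic accessory parameters. Let $\mathcal E^\dagger$ be the field of overconvergent functions on a principal component (§1.3). It contains the algebraic functions.

**Theorem B.** *If $p\ge7$, then $x_1,\dots,x_n$ are algebraically independent over $\mathcal E^\dagger$, and at least one $\Phi^*m_i$ is transcendental over $\mathcal E^\dagger$. In particular, neither $\sigma$ nor $\Phi$ is overconvergent, and $\Phi$ is not a branch of a generically finite algebraic correspondence. Moreover, the canonical curves over $W(\overline{\mathbb F}_p)$, with their canonical indigenous bundles, are Zariski dense in the generic fibre of $\mathcal S$.*

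For $r=0$, Y. Wakabayashi [Wa] proved a $p$-adic version of Kawai's theorem: $\sigma$ identifies Goldman's form with the Liouville form. Writing $\partial_i=\partial/\partial m_i$, it follows that
$$\partial_ix_j-\partial_jx_i\ \text{ is an algebraic function.}\tag{1}$$
We show that there is no further relation, of any order.

**Theorem C.** *If $p\ge7$ and $r=0$, the functions*
$$\partial_{i_1}\cdots\partial_{i_{j-1}}x_{i_j}\qquad(j\ge1,\ \ i_1\le\dots\le i_j)$$
*are algebraically independent over $\mathcal E^\dagger$.*

These are statements about functions on principal components. We do not prove that any individual canonical curve has transcendental moduli.

Let us comment on the proofs. Modulo $p$, we degenerate to one-dimensional strata, where the monodromy can be read off from a smooth plane curve of Lamé polynomials. Next we extend Mochizuki's renormalized Frobenius pull-back to a correspondence across the non-ordinary divisor. It yields a nonlinear functional equation $p^2\Phi(\varphi)=\Theta(\varphi)$ for the uniformization. The poles of $\varphi$ modulo $p^N$ grow too fast for overconvergence, but more slowly than those of the connection defined by $\mathbb L$. Big monodromy turns these two growth statements into Theorems B and C. The Appendix contains the lemmas on Laurent series that we need.

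Several ingredients come from earlier work. Computing monodromy by degeneration follows [FC] and [Ek]. The description of nilpotent indigenous bundles by polynomial solutions goes back to Dwork and Ihara, and was developed by Bouw–Wewers [BW]. Logarithmic decay was introduced in [DS] and related to monodromy by Kramer-Miller [KM]. Our use of differentials is modelled on Ax [Ax]. Deducing differential transcendence from a difference equation is in the tradition of Hölder's theorem (cf. [HS]). The behaviour of Goldman's form under Frobenius is due to Wakabayashi.

## 1. The $p$-adic Teichmüller uniformization

In this section we fix notation and state the results of [Mz] that we use. Throughout, $p\ge7$, $\ell=(p-1)/2$, $k=\overline{\mathbb F}_p$ and $W=W(k)$. Frobenius liftings are semilinear over $W$, and we write $\Phi(f)$ for $\Phi^*f$.

### 1.1. Indigenous bundles

Let $X$ be a pointed stable curve with marked divisor $D$ and logarithmic dualizing sheaf $\omega$. Put
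$$Q=H^0(X,\omega^2(-D)),\qquad Q^+=H^0(X,\omega^2).$$
Residues trivialize the even powers of $\omega$ at marked points and nodes, so their sections have *values* there.

An indigenous bundle is a flat logarithmic $\mathrm{PGL}_2$-torsor with a Borel reduction, the Hodge reduction, which is locally of the form
$$d+\begin{pmatrix}0&q\\1&0\end{pmatrix}\alpha .$$
Here $\alpha$ generates $\omega$, and $q$ vanishes at the marked points. Indigenous bundles form a torsor under $Q$. They pull back along log étale covers, and indigenous bundles on the pointed normalization glue to one on $X$ [Mz, Ch. I, §2]. A bar over a moduli stack indicates that stable curves are allowed.

### 1.2. Ordinary nilpotent indigenous bundles

In characteristic $p$, let $\psi$ be the $p$-curvature. The *Verschiebung* is $V=\det\psi\in F^*Q$. Minus the lower left entry of $\psi$ is the *square Hasse invariant* $h\in H^0(\omega^{p-1})$. It has value $1$ wherever the residue is nilpotent. Using the relative Cartier operator $C$, put
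$$U:Q^+\to F^*Q^+,\qquad U(\eta)=C(h\eta).$$
This map sends $Q$ into $F^*Q$, and it preserves values at points with nilpotent residue. Unless stated otherwise, $U$ means its restriction to $Q$.

An indigenous bundle is *nilpotent* if $V=0$, *admissible* if $\psi$ vanishes nowhere, and *ordinary* if $U$ is bijective. We write $\mathcal N$ for the nilpotent locus, and $\mathcal N^{\rm adm}$, $\mathcal N^{\rm ord}$ for its admissible and ordinary parts. We use the following facts.

**(M1)** $\overline{\mathcal N}$ is finite and flat over $\overline{\mathcal M}_k$. The stack $\mathcal N^{\rm adm}$ is smooth of dimension $n$. Ordinary nilpotent bundles are admissible. [Mz, Ch. II, §§2–3]

**(M2)** For smooth $X$, a lifting of $X^{(1)}$ modulo $p^2$ defines a flat bundle, its FL-bundle. Compatibly with families, projectivization identifies the liftings whose FL-bundle is indigenous with the nilpotent admissible indigenous bundles. [Mz, Ch. II, §1 and Prop. 2.5]

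**(M3)** The canonical pair $(\Phi,\sigma)$ satisfies $\mathbb F^*\Phi^*\sigma\cong\sigma$, where $\mathbb F^*$ is the renormalized Frobenius pull-back recalled in §3.1. Modulo $p$, the section $\sigma$ is tautological and $p^{-1}d\Phi:F^*Q\to Q$ equals $\pm U^{-1}$. [Mz, Ch. III, Prop. 2.3 and Thm. 2.8]

**Lemma 1.2.1.** *Suppose that a first order deformation changes the connection by $\epsilon\beta$ on an open part of the curve. Then $V$ changes by $\epsilon\,C(\operatorname{tr}(\psi\beta))$.*

*Proof.* Let $\partial$ be a coordinate derivation. Jacobson's formula shows that $\psi(\partial)$ changes by $\epsilon(\operatorname{ad}\nabla_\partial)^{p-1}\beta(\partial)$. Since $\psi$ is horizontal, $V=-\frac12\operatorname{tr}\psi^2$ changes by $-\epsilon\,\partial^{p-1}\operatorname{tr}(\psi\beta(\partial))$. ∎

Thus $dV=-U$ on vectors that are vertical for $\mathcal S\to\mathcal M$. By (M1), $dV$ is surjective along $\mathcal N^{\rm adm}$. Hence the Jacobian determinant of $\mathcal N^{\rm adm}\to\mathcal M$ is a unit times $\det U$.

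Over $k$ the sign in (M3) can be scaled away. So $\mathbb L/p\mathbb L$ is isomorphic to
$$\mathbb L_1=\{\eta\in Q: U(\eta)=1\otimes\eta\},$$
which is a local system on all of $\overline{\mathcal N}^{\rm ord}$. Replacing $Q$ by $Q^+$ defines $\mathbb L_1^+$.

A three-pointed line has a unique indigenous bundle, and it is nilpotent. Gluing these gives a nilpotent indigenous bundle on each totally degenerate curve. It is ordinary, because the values at the $n$ nodes are coordinates on $Q$. A component is *principal* if its closure in $\overline{\mathcal N}^{\rm ord}$ contains such a point.

### 1.3. Overconvergent functions

Let $M$ be an affine open part of the moduli scheme over $W$ of pointed curves with level $3$ structure. We assume that it has étale coordinates $m_i$ and a section $\sigma_0$ of $\mathcal S$. Then $\mathcal S_M$ has coordinates $(m,x)$.

Choose a generic point of $\widehat{\mathcal N}^{\rm ord}\times_{\mathcal M}M$ above a principal component. Let $\mathcal O_{\mathcal E}$ be its completed local ring, and put $\mathcal E=\mathcal O_{\mathcal E}[1/p]$. Let $\mathcal O^{\rm alg}\subset\mathcal O_{\mathcal E}$ consist of the elements algebraic over $W[m]$.

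We define $\mathcal E^\dagger$ as the subfield of $\mathcal E$ generated by $\mathcal O^{\rm alg}$ and all
$$G(pb_1,\dots,pb_s),\qquad G\in W[[T_1,\dots,T_s]],\quad b_i\in\mathcal O^{\rm alg}.$$
It contains every Monsky–Washnitzer series $\sum p^jP_j(b)$ with $\deg P_j\le c(j+1)$. Indeed, each monomial of $P_j$ is a product of $j+1$ monomials of degree at most $c$.

Theorems B and C do not depend on the choice of the open set $M$, of $m$, or of $\sigma_0$. For Theorem C, note that by (1) the listed derivatives up to a given order generate the same field for every choice.

## 2. Monodromy modulo $p$

In this section we prove Theorem A modulo $p$. We also find a divisor along which $\mathcal N^{\rm adm}\to\mathcal M$ is tamely ramified.

### 2.1. The Lamé curve

Let $P=\prod_{i=1}^3(\wp-e_i)$ with $\sum e_i=0$. Let $E$ be the curve $\wp'^2=4P$ with origin $O$, and put $\alpha=d\wp/\wp'$. Since $\ell(\ell+1)=-1/4$ in $k$, the indigenous bundles on $(E,O)$ are given by the equations
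$$\mathcal LH=\lambda H,\qquad \mathcal L=4P\,\partial_\wp^2+2(\partial_\wp P)\,\partial_\wp-\ell(\ell+1)\wp .$$

Let $\mathcal P$ be the span of the $(\wp-e_1)^a$ with $0\le a\le\ell/2$ and $a\equiv\ell/2 \bmod \mathbb Z$. Its dimension is $d=\lfloor\ell/2\rfloor+1$, so $2\le d<p$. The operator $\mathcal L$ is tridiagonal on these powers. It raises $a$ with coefficient $(2a-\ell)(2a+\ell+1)$ and lowers it with coefficient $2a(2a-1)\partial_\wp P(e_1)$. Hence it preserves $\mathcal P$, and
$$\Gamma:\ \det(\lambda-\mathcal L|_{\mathcal P})=0$$
is a curve of degree $d$ in the projective plane with coordinates $(\lambda,e)$. It is finite over the $e$-line.

The raising coefficients are nonzero for $a<\ell/2$. So at each point of the cone over $\Gamma$ there is a unique monic eigenvector $H$ of degree $\ell/2$, and its coefficients are polynomials in $(\lambda,e)$.

We represent the three cusps of the $e$-line by the permutations of $(-2,1,1)$. There, with $u=\wp-1$, we have $P=u^2(u+3)$, and $\mathcal L$ is triangular for the order in $u$. The points of $\Gamma$ above a cusp are therefore
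$$\lambda=3j^2-\ell(\ell+1),\qquad j=\operatorname{ord}_uH^2 .$$
The integer $j$ runs through the even numbers in $[0,\ell]$, except when $\ell$ is odd and $e_1=1$, where it runs through the odd ones. These values of $\lambda$ are distinct, so $\Gamma$ is étale above the cusps. The residue at the node is nilpotent exactly when $j=0$.

**Lemma 2.1.1.** *The curve $\Gamma$ is smooth and irreducible. Away from the cusps it is a component of $\mathcal N^{\rm adm}_{1,1}$ with level $2$ structure, and $h=H^2\alpha^{p-1}$ on it.*

*Proof.* Suppose $E$ is smooth. A zero of $H$ has order at most $\ell$, and this order is $0$ or $1$ modulo $p$ by the differential equation. So the zeros are simple, and the horizontal vector $(-H',H)$ vanishes nowhere on $E\setminus O$.

The traceless endomorphism $\psi$ kills this vector. Hence $\psi$ is the nilpotent endomorphism given by the square of the vector, multiplied by a function regular on $E\setminus O$. Both $h$ and $H^2\alpha^{p-1}$ have value $1$ at $O$. So the function is constant, the formula for $h$ holds, and $\psi$ is nilpotent and nowhere zero.

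The curve $\Gamma$ is reduced because it is étale above the cusps. By (M1) it is smooth elsewhere too. A smooth plane curve is irreducible. ∎

The same curve serves for type $(0,4)$. The pointed curve $(E,E[2])$ covers both $(\mathbb P^1;e_1,e_2,e_3,\infty)$ and, by duplication, $(E,O)$. Indigenous bundles on either quotient correspond to those on $(E,E[2])$ that are invariant under $-1$ and $E[2]$. The space $Q^+$ of $(E,O)$ corresponds to the part of $Q^+$ of the line that is invariant under the Klein four-group. This correspondence respects $U$ and $V$.

After base change, the covers extend to log étale covers of stable curves at the cusps, and these preserve nilpotence of residues in both directions. So, up to permuting the $e_i$, a branch of $\Gamma$ with $j=0$ passes through any given totally degenerate point of $\overline{\mathcal N}^{\rm ord}_{1,1}$ or $\overline{\mathcal N}^{\rm ord}_{0,4}$.

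### 2.2. A local system of rank two

Let $J$ and $K$ be the coefficients of $\wp^{p-1}$ and $\wp^{p-2}$ in $H^2P^\ell$, which is monic of degree $2p-2$. In the basis $\alpha^2,\wp\alpha^2$ of $Q^+$ we have
$$U(\alpha^2)=J\alpha^2,\qquad U(\wp\alpha^2)=(\wp+K)\alpha^2 .$$
So $(f+f_1\wp)\alpha^2$ lies in $\mathbb L_1^+$ if and only if $f_1\in\mathbb F_p$ and $f^p=Jf+Kf_1$. Here $J$ and $K$ are sections of $\mathcal O_\Gamma(p-1)$ and $\mathcal O_\Gamma(p)$. Note that $J$ is also the coefficient of $u^{p-1}$ in $H^2P^\ell$.

**Proposition 2.2.1.** *The monodromy group of $\mathbb L_1^+$ on $\{J\ne0\}\subset\Gamma$ is the full affine group $\mathbb F_p\rtimes\mathbb F_p^\times$.*

*Proof.* We first show that the Kummer character of $J^{1/(p-1)}$ is surjective. Near a cusp write $P=(u^2-\epsilon^2)(u+3)$. Then $\epsilon$ is a uniformizer on every branch of $\Gamma$.

Suppose $\ell$ is odd. On a branch with $j=1$, the polynomial $H^2$ is $u-\epsilon$ times a unit at $u=\epsilon=0$. So $J$ has a simple zero there, and the character is surjective.

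Suppose $\ell$ is even. On a branch with $j=2$, the polynomial $H$ is even in $\epsilon$ by symmetry. So the lowest homogeneous part of $H^2P^\ell$ is a nonzero multiple of $u^2(u^2-\epsilon^2)^\ell$, and $J$ has a zero of order exactly two. The image therefore contains the squares. If it contained nothing else, we would have $J=s^2$ with $s\in H^0(\mathcal O_\Gamma(\ell))$. The involution $e_2\leftrightarrow e_3$ fixes $J$, so it sends $s$ to $\pm s$. It acts by $\epsilon\mapsto-\epsilon$ on every branch above $(-2,1,1)$. But $s$ has order $0$ on the branch $j=0$ and order $1$ on the branch $j=2$. This is a contradiction.

It remains to find a nontrivial translation. If there were none, the group would have order prime to $p$ and would fix a point of the affine line. Then $f^p-Jf=K$ would have a solution that is a rational section of $\mathcal O_\Gamma(1)$. Being integral, it is regular, so it is a linear form in $(\lambda,e)$.

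At a cuspidal point with $j>0$, the polynomial $H^2P^\ell$ is divisible by $u^p$. Hence $J=0$ and $U(u\alpha^2)=u\alpha^2$, which gives $K=-1$ and $f=-1$. Since $\ell\ge3$, every cusp has such a point above it, and some cusp has two. So $f$ is independent of $\lambda$, and it equals $-1$ at the three permutations of $(-2,1,1)$. These vectors have sum zero, which gives $-3=0$, a contradiction. ∎

### 2.3. Gluing

**Proposition 2.3.1.** *On a principal component, $\mathbb L_1$ has monodromy group $\mathrm{GL}_n(\mathbb F_p)$.*

*Proof.* Since $\overline{\mathcal N}^{\rm ord}$ is smooth, adding the boundary does not change the monodromy group. Take a totally degenerate base point. The values $v_1^*,\dots,v_n^*$ at the nodes are coordinates on the fibre of $\mathbb L_1$. Let $v_i$ be the dual basis.

Smooth only the node $i$. This creates one component $Y$ of type $(0,4)$ or $(1,1)$. Give it the indigenous bundles of §2.1, and glue it to the remaining three-pointed lines. There is an exact sequence
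$$0\to Q_Y\to Q\to k^{n-1}\to0,$$
and $U$ is the identity on the quotient. So the glued bundle is ordinary exactly when $J\neq0$. The monodromy along this family has the form $v\mapsto v+\mu(v)v_i$, where $\mu(v)$ depends only on the restriction of $v$ to $Y$.

Let $s_i^*$ be the sum of the $v_j^*$ over those marked points of $Y$ that belong to nodes $j$. In type $(0,4)$, the Klein group commutes with the monodromy, fixes $v_i$, and permutes the marked points transitively. So in both types $\mu$ is a combination of $v_i^*$ and $s_i^*$. By Proposition 2.2.1, all the transformations
$$v\mapsto v+\big((a-1)v_i^*(v)+c\,s_i^*(v)\big)v_i\qquad(a\in\mathbb F_p^\times,\ c\in\mathbb F_p)$$
occur.

Taking $c=0$ and varying $i$, we obtain the diagonal torus. If the nodes $i\ne j$ lie on a common component, then $v_j^*$ occurs in $s_i^*$ with coefficient $1$ or $2$. A commutator with the torus then gives the elementary matrices in position $(i,j)$. The curve is connected, so these elements generate $\mathrm{GL}_n(\mathbb F_p)$. ∎

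**Proposition 2.3.2.** *The closure of a principal component in $\mathcal N^{\rm adm}$ contains a prime divisor $\Delta$ along which the map to $\mathcal M$ has separable residue extension and ramification index $\nu$ with $2\le\nu<p$.*

*Proof.* The connected cover $\Gamma$ of the $e$-line has degree $d\ge2$. So it has a ramification point, which is not above a cusp and has index $\nu_0\le d<p$. Glue as above to obtain an admissible point $z_0$ of $\overline{\mathcal N}$.

On this stratum, suppose the residue at a node has square $q$. Then the value of $V$ at that node is $-q(q^\ell-1)^2$. Near $q=0$, its vanishing is scheme-theoretically equivalent to $q=0$. So the inverse image of the stratum in $\overline{\mathcal N}$ coincides with $\Gamma$ formally at $z_0$.

The stratum is cut out by $n-1$ equations. By (M1), $\overline{\mathcal N}$ is therefore regular at $z_0$, of local degree $\nu_0$ over $\overline{\mathcal M}$. The divisor $\det U=0$ passes through $z_0$. It contains no boundary branch there, since each such branch contains $\Gamma$. Along any of its components through $z_0$, the generic local degree is at most $\nu_0<p$. The assertion follows. ∎

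**Remark 2.3.3.** The hypotheses of Theorem A cannot simply be dropped. The form $h^{1/(p-1)}$ is logarithmic up to a constant [BW]. So its square is an eigenvector of $U$ whenever it belongs to $Q$.

For $r=0$ and $p=3$ this square is $h$ itself. For $r=0$ and $p=5$ it is a square root of $h$, which exists on principal components. Indeed, the square roots $(1-z+z^2)(dz/z(1-z))^2$ on the three-pointed lines have all values $1$ and therefore glue, and the obstruction is a $2$-torsion line bundle. In both cases $\mathbb L_1$ is reducible.

For $p=7$, the solution $H=\wp'$ defines a non-principal component of type $(0,4)$. On it $J$ is a multiple of $\prod_{i<j}(e_i-e_j)^2$, so the monodromy is not surjective.

## 3. Frobenius near the non-ordinary divisor

In this section we derive the functional equation of the uniformization and estimate the poles of its solution. All curves are now smooth.

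### 3.1. Renormalized Frobenius pull-back

Let $X$ and $X'$ be pointed curves over a flat $p$-adic base, with $X'\cong X^{(1)}$ modulo $p$. Let $P'$ be an indigenous bundle on $X'$, locally $\nabla=\partial+\left(\begin{smallmatrix}0&q'\\1&0\end{smallmatrix}\right)$ in a coordinate $\zeta'$. Multiplying the second basis vector by $p$ turns $p\nabla$ into
$$\widetilde\nabla=p\partial+\begin{pmatrix}0&p^2q'\\1&0\end{pmatrix}.$$
For a local lifting $F:X\to X'$ of Frobenius, $\mathbb F^*P'$ is the connection
$$d+\begin{pmatrix}0&p^2F^*q'\\1&0\end{pmatrix}\frac{F^*d\zeta'}{p}.\tag{2}$$
The connections for two liftings are glued by the Taylor series $\sum_j\delta^j\widetilde\nabla^j/j!$, where $p\delta$ is the difference of the two images of $\zeta'$. At marked points one uses $\log\zeta'$ in place of $\zeta'$. This is the construction of [Mz, Ch. III, §2] and [Wa, §2.1], written in coordinates.

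The operator $\widetilde\nabla^j$ is divisible by $p^{j-1}$. So the series converges for every $P'$, and its terms with $j\ge3$ vanish modulo $p^2$. Consequently, *modulo $p^2$, the bundle $\mathbb F^*P'$ is independent of the choice of $P'$ on $X'$.* Modulo $p$ it is the projectivized FL-bundle of $X'$.

### 3.2. The Frobenius correspondence

Consider the $p$-adic completion of $M\times\mathbb A^n\times\mathbb A^n$, with coordinates $(m,a,x')$. It carries the curve $X$ with moduli $m$. It also carries a pair $(X',P')$, classified by the semilinear map $\pi'$ to $\mathcal S_M$ which covers Frobenius on $M_k$ and satisfies
$$\pi'^*m_i=m_i^p+pa_i,\qquad\pi'^*x_i=x_i'.$$
Let $\mathcal W$ be the locus where $\mathbb F^*P'$ is indigenous, and let $\pi:\mathcal W\to\mathcal S_M$ classify $(X,\mathbb F^*P')$.

A Hodge reduction has no infinitesimal deformations, and its obstruction space $H^1(\omega^{-1})$ has dimension $n$. So $\mathcal W$ is locally defined by $n$ equations. By (M2), its special fibre is $\mathcal N^{\rm adm}_M\times\mathbb A^n$, which is smooth of codimension $n$. Hence $\mathcal W$ is smooth over $W$.

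Choose a divisor above that of Proposition 2.3.2, in the closure of the generic point of §1.3, and call it $\Delta$ again. We may choose $M$, the $m_i$, and an affine neighbourhood $Z=\operatorname{Spec}A_1\subset\mathcal N_M^{\rm adm}$ of its generic point with the following properties.

- The non-ordinary locus of $Z$ is $\Delta=\{t=0\}$, and $m_1$ is a unit times $t^\nu$.
- The functions $t,m_2,\dots,m_n$ are étale coordinates on $Z$.
- The $2n$ coordinates $(m,x)$ split into two $n$-tuples $(z,v)$, where $z$ is a system of étale coordinates on $Z$.

Let $A$ be the $p$-adically complete lifting of $A_1$ that is étale over $W\langle z\rangle$. Lift $t$ to $A$, and let $B$ be the $p$-adic completion of $A[1/t]$.

**Proposition 3.2.1.** *The completion of $\mathcal W$ along the graph $\{x'=x^p\}\subset Z\times\mathbb A^n$ is $\operatorname{Spf}A[[y_1,\dots,y_n]]$, in such a way that the following hold.*

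1. *$\pi^*z=z$ and $\pi^*v=v_0+p^2y$, with $v_0\in A^n$.*
2. *Modulo $p^2$, each $a_i$ belongs to $A/p^2A$.*
3. *Modulo $(p,y)$, the vectors $\eta_j=d\pi'(\partial/\partial y_j)$ form a basis of the vertical space $F^*Q$, and $dV\big(p^{-2}d\pi(\partial/\partial y_j)\big)=-\eta_j$.*

*Proof.* By étaleness, $z\mapsto\pi^*z$ extends to $A$. The completed ring is then $A[[\epsilon]]$, where $\epsilon_j$ is $x_j'$ minus a lift of $x_j^p$ to $A$. By §3.1, the scheme $\mathcal W$ modulo $p^2$ is a product with the $x'$-space, and $\pi$ and $a$ factor through the other factor. This gives assertion 2. It also gives $\pi^*v=v_0+p^2y(\epsilon)$ with $y(0)=0$.

Take a local coordinate $\zeta$ on the universal curve, and the lifting $F^*\zeta'=\zeta^p$. There is a unique gauge transformation that takes (2) to the normal form of §1.1. Modulo $p^2$ it does not depend on $\epsilon$. Apply $p^{-2}\partial/\partial\epsilon_j$ to the gauge identity, holding $\zeta$ fixed, and reduce modulo $(p,\epsilon)$. We find that the deformation $p^{-2}d\pi(\partial/\partial\epsilon_j)$ is locally given, up to gauge, by
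$$\beta=\begin{pmatrix}0&F^*\eta\\0&0\end{pmatrix}\zeta^{p-1}d\zeta,$$
where $\eta\,d\zeta'^2$ is the quadratic differential $1\otimes dm_j$.

In this frame $\psi(\partial_\zeta)=-\left(\begin{smallmatrix}0&0\\1&0\end{smallmatrix}\right)$. By Lemma 1.2.1, $dV$ takes the value $-1\otimes dm_j$ on this deformation. These values are independent, so $\partial y/\partial\epsilon$ is invertible. Hence $A[[\epsilon]]=A[[y]]$, and assertion 3 follows by linearity. ∎

By (M3), the pair $(\Phi,\sigma)$ defines a map $\iota$ from the part of $\widehat{\mathcal N}^{\rm ord}_M$ over $Z\setminus\Delta$ to $\mathcal W$, with
$$\pi\iota=\sigma,\qquad\pi'\iota=\sigma\Phi .$$
It identifies the coordinate ring of that part with $B$. Put $\varphi=\iota^*y\in(pB)^n$.

By étaleness, $z\mapsto\pi'^*z$ extends to a homomorphism $\widetilde\Phi:A\to A[[y]]$ that lifts Frobenius modulo $(p,y)$. Put $\Theta=\pi'^*v-\widetilde\Phi(v_0)\in A[[y]]^n$. Then
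$$\Phi(f)=\widetilde\Phi(f)(\varphi)\quad(f\in A),\qquad p^2\Phi(\varphi)=\Theta(\varphi).\tag{3}$$
The coefficients of $\widetilde\Phi$ and $\Theta$ have no poles along $\Delta$.

Since $d\pi$ is invertible after inverting $p$, the map $(\pi^*)^{-1}\pi'^*$ is a $\Phi$-semilinear endomorphism of $\sigma^*\Omega_{\mathcal S}\otimes\mathcal E$. We denote it by $\Phi$ as well. It preserves the conormal space $N^\vee$ of $\sigma$.

**Corollary 3.2.2.** *The matrix $\partial\Theta/\partial y$ modulo $(p,y)$ is invertible on $Z\setminus\Delta$. The module $(N^\vee,p^2\Phi)$ has a unit-root lattice whose reduction corresponds to $\mathbb L_1^\vee$.*

*Proof.* On the ordinary locus the vertical vectors map isomorphically to the normal bundle. So the $\eta_j$ form a basis of its Frobenius pull-back, which is the first assertion. The map $d\pi\circ(d\pi')^{-1}$ on normal bundles is divisible by $p^2$. Since $dV=-U$ on vertical vectors, Proposition 3.2.1(3) shows that the quotient by $p^2$ reduces to $U^{-1}$. ∎

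### 3.3. The first poles

Put
$$\theta_i=p^{-1}d\Phi(m_i)=m_i^{p-1}dm_i+d(\iota^*a_i),\qquad b=\frac{dm_1\wedge\dots\wedge dm_n}{\theta_1\wedge\dots\wedge\theta_n},\qquad\rho=\frac1p\log\frac{\Phi(b)}{b^p}.$$
The $\theta_i$ are regular along $\Delta$ modulo $p^2$. By (M3), $b\equiv\pm\det U$ modulo $p$. By §1.2, this is a unit times the Jacobian determinant of $Z\to M_k$. Hence *the $\theta_i$ modulo $p$ form a basis of $\Omega_Z$ on all of $Z$.* It follows that $b$ is regular modulo $p^2$, and that $b$ modulo $p$ vanishes to order $\nu-1$ along $\Delta$.

Complete $t=t_1$ to étale coordinates $t_1,\dots,t_n$ on $A$. Let $\Lambda$ be the completion of $(A/t)_{(p)}$. The coordinates give an embedding $A\subset\Lambda[[t]]$, and hence an embedding of $\mathcal O_{\mathcal E}$ into the $p$-adic completion $\mathcal O$ of $\Lambda((t))$. Let $\Phi_0$ be the Frobenius lifting with $t_i\mapsto t_i^p$, and put $\varepsilon_i=\Phi(t_i)-t_i^p$. Then $\Phi$ extends to $\mathcal O$ by Taylor's formula
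$$\Phi(f)=\sum_{I}\Phi_0(\partial_t^If/I!)\,\varepsilon^I,\tag{4}$$
where $I$ runs through the multi-indices for $t_1,\dots,t_n$.

**Lemma 3.3.1.** *Modulo $p$, the function $\varepsilon_1/p$ has a pole of order at least $p-1$, and $\rho$ has a pole of order at most $p\nu$. For a suitable choice of $t_2,\dots,t_n$, the coefficient of $t^{1-p\nu}$ in $\rho$ is a unit.*

*Proof.* First take $t_i\equiv m_i$ modulo $p^2$ for $i\ge2$. Write $\delta_i=\varepsilon_i/p$ and $f_{,i}=\partial f/\partial t_i$, and compute modulo $p$. For $i\ge2$, the function $\delta_i=a_i$ is regular. Applying (4) to $m_1$ shows that $\beta=(m_{1,1})^p\delta_1$ is regular.

The chain rule gives
$$\theta_1=\sum_i(m_{1,i})^p\,(t_i^{p-1}dt_i+d\delta_i).$$
All the $m_{1,i}$ vanish on $\Delta$. So $d\beta=\theta_1\ne0$ in $\Omega_Z|_\Delta$, and $\beta$ vanishes to order at most one. Thus $\delta_1$ has a pole of order at least $p(\nu-1)-1\ge p-1$.

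Applying (4) to $b$ gives
$$\rho=\beta\cdot\Big(\frac{b_{,1}}{b\,m_{1,1}}\Big)^p+O(t^{-p(\nu-1)}).$$
The fraction has a pole of order exactly $\nu$, because $p\nmid\nu(\nu-1)$. Finally, replace the $t_i$, $i\ge2$, by $t_i+c_it$ with constants chosen so that $\beta_{,1}$ is nonzero on $\Delta$. A $p$-th power involves only powers of $t^p$, so the coefficient of $t^{1-p\nu}$ is now nonzero. ∎

We fix such coordinates from now on.

### 3.4. Growth of the poles

For $f=\sum c_it^i\in\mathcal O[1/p]$ and $s\ge0$, put
$$w_s(f)=\inf_i\,\big(\operatorname{ord}_pc_i+is\big).$$
For a vector, take the minimum over its entries. We call $f$ *overconvergent along $\Delta$* if $w_s(f)>-\infty$ for some $s>0$. We call $f\in\mathcal O$ *slow* if the order of its pole modulo $p^{N+1}$ is $O((p-1)^N)$.

**Proposition 3.4.1.** *The vector $\varphi$ is not overconvergent along $\Delta$.*

*Proof.* Call $s$ *good* if $0<s\le1/p$ and $w_s(\varphi)\ge ps$. The function $s\mapsto w_s(\varphi)$ is concave, and $w_0(\varphi)\ge1$. So good numbers exist if $\varphi$ is overconvergent.

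Let $s$ be good. By (3), each $\varepsilon_i$ is the value at $\varphi$ of an element of $(p,y)A[[y]]$. Hence $w_s(\varepsilon_i)\ge ps$. Lemma 3.3.1 gives $w_s(\varepsilon_1)\le1-(p-1)s$. Therefore
$$s\le 1/(2p-1).$$
Lemma 5.1.1 and (3) give $w_{ps}(\varphi)\ge w_s(\Phi\varphi)\ge-2$. By concavity,
$$w_{\kappa s}(\varphi)\ge1-3\kappa/p\qquad(0\le\kappa\le p).$$
Take $\kappa=\big(\frac p{2p-1}+\frac3p\big)^{-1}$. Then $1<\kappa<2$, because $p\ge7$. Moreover
$$1-\frac{3\kappa}p=\frac{\kappa p}{2p-1}\ge p\kappa s .$$
So $\kappa s$ is good. Iterating, we obtain arbitrarily large good numbers, which is absurd. ∎

**Proposition 3.4.2.** *The entries of $\varphi$ and the $\varepsilon_i$ are slow.*

*Proof.* Let $\Theta'=(\partial\Theta/\partial y)(0)$. By Corollary 3.2.2, we can choose an integer $c\ge1$ bounding the poles of $\Theta'^{-1}$ modulo $p$. Put $P_j=c(p-1)^j$. Then $P_i+P_j\le P_{i+j}$ for $i,j\ge1$.

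Suppose inductively that
$$\varphi=f+p^Nf_N,\qquad f=\sum_{1\le j<N}p^jf_j,\qquad f_j\in t^{-P_j}\Lambda[[t]]^n .$$
By (3), the $\varepsilon_i$ have expansions with the same bounds modulo $p^N$. The functional equation gives
$$p^N\Theta'f_N\equiv p^2\Phi(f)-\Theta(f)\pmod{p^{N+1}}.$$
Modulo $p^{N+1}$, the pole of $\Theta(f)$ has order at most $2P_{N-1}$, as one sees by splitting one factor off each product. By (4) and the inequality $p+P_j\le pP_j$, the pole of $p^2\Phi(f)$ has order at most $pP_{N-2}$. Both bounds are at most $P_N/2$. So $f_N$ modulo $p$ has a pole of order at most $c+P_N/2\le P_N$. This completes the induction. ∎

## 4. Proofs of the theorems

### 4.1. Proof of Theorem A

Let $\mathcal E^{\rm ur}$ be the completed maximal unramified extension of $\mathcal E$. Choose a basis $\alpha_1,\dots,\alpha_n$ of $\mathbb L$ over it, and write
$$\alpha_1\wedge\dots\wedge\alpha_n=\gamma\,dm_1\wedge\dots\wedge dm_n .$$
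The Galois group acts on $\gamma$ through the character $\chi=\det\mathbb L$, and $\Phi(\gamma)=b\gamma$. So $\gamma^{p-1}/b\equiv1$ modulo $p$. The element $\tau=p^{-1}\log(\gamma^{p-1}/b)$ satisfies
$$\tau-\Phi(\tau)=\rho.\tag{5}$$

Suppose that $\chi^{p-1}\equiv1$ modulo $p^2$. Then $\tau$ modulo $p$ is a rational function on $Z$ with $\tau-\tau^p=\rho$. Its pole along $\Delta$ has order at most $\nu$. So $t^{1-p\nu}$ does not occur in $\tau-\tau^p$, contrary to Lemma 3.3.1. Together with Proposition 2.3.1, this shows that $\chi$ is surjective on the fundamental group of the principal component.

Now let $n\ge2$. The closed commutator subgroup of the monodromy group maps onto $\mathrm{SL}_n(\mathbb F_p)$. For $p\ge5$, a closed subgroup of $\mathrm{SL}_n(\mathbb Z_p)$ with this property is the whole group [Se, Ch. IV, §3.4, Lemma 3 and Exercise 1]. Theorem A follows. ∎

We shall also need the effect of the level structure. For $n\ge2$, the order of $\mathrm{PSL}_n(\mathbb F_p)$ is at least $p^{n^2-2}$, which exceeds that of $\mathrm{Sp}_{2g}(\mathbb F_3)$. So the image modulo $p$ of $\operatorname{Gal}(\mathcal E^{\rm ur}/\mathcal E)$ is a noncentral normal subgroup of $\mathrm{GL}_n(\mathbb F_p)$. By the same lemma, *the image of this Galois group contains $\mathrm{SL}_n(\mathbb Z_p)$.*

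### 4.2. Analytic differentials

The correspondence $\mathcal W$ is only analytic, so $\Phi$ need not preserve algebraic relations. We therefore work with a larger class of relations.

Let $R\subset\mathcal O_{\mathcal E}$ be the ring of slow elements, and put $L=R[1/p]$. By Proposition 3.4.2 and Lemma 5.2.1, $R$ is a henselian discrete valuation ring with completion $\mathcal O_{\mathcal E}$. It contains $A$ and $\varphi$. It is stable under $\Phi$, under the $\partial/\partial z_i$, and under substitution of elements of $pR$ into power series over $A$. A henselian valued field of characteristic zero is algebraically closed in its completion, so $\mathcal E^\dagger\subset L$.

Let $\Omega_L$ be the $L$-vector space generated by the $dz_i$ and by symbols $dY$ for $Y\in pR$, subject to
$$\sum_i\frac{\partial G}{\partial z_i}(Y)\,dz_i+\sum_j\frac{\partial G}{\partial T_j}(Y)\,dY_j=0\tag{6}$$
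whenever $G\in A[[T_1,\dots,T_s]]$ and $G(Y_1,\dots,Y_s)=0$. The rule $df=p^{-1}d(pf)$ extends $d$ to a derivation $L\to\Omega_L$. It obeys the chain rule for all such series.

Put $\Omega^{\rm an}=\Omega_L\otimes_L\mathcal E$. It maps onto the $n$-dimensional space of continuous differentials of $\mathcal E$. Let $\mathcal C$ be the kernel, and put
$$\vartheta(f)=df-\sum_i(\partial_if)\,dm_i\in\mathcal C .$$
Then $\vartheta$ is a derivation of $L$ that vanishes on $\mathcal E^\dagger$. So *elements with linearly independent images under $\vartheta$ are algebraically independent over $\mathcal E^\dagger$.*

**Lemma 4.2.1.** *The rule $\Phi(df)=d\Phi(f)$ defines a semilinear endomorphism of $\Omega^{\rm an}$ that preserves $\mathcal C$. Moreover, $\mathcal C$ has a flat connection such that*
$$\nabla_{\partial_i}\vartheta(f)=\vartheta(\partial_if),\qquad\Phi\circ\nabla_{\partial_i}=\nabla_{\partial_i'}\circ\Phi,$$
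*where the $\partial_i'$ are the derivations dual to the coordinates $\Phi(m_i)$.*

*Proof.* Apply $\Phi$ to an identity $G(Y)=0$. By (3), the result is an identity of the same kind among $\varphi$ and $\Phi(Y)$. So $\Phi$ respects (6).

Likewise, applying $\xi=\partial/\partial z_i$ gives an identity among $Y$ and $\xi Y$. So the Lie derivative $e\,df\mapsto\xi(e)\,df+e\,d(\xi f)$ is well defined. These operators commute and preserve $\mathcal C$, so they define $\nabla$.

Expanding $d(\xi f)$ by means of $\xi f=\sum_j\xi(m_j)\partial_jf$ gives $\nabla_\xi\vartheta(f)=\sum_j\xi(m_j)\vartheta(\partial_jf)$. This is the first formula. The same computation applies to the coordinates $\Phi(m_i)$ and the corresponding map $\vartheta'$. Since $\Phi\vartheta=\vartheta'\Phi$ and $\Phi\partial_i=\partial_i'\Phi$, the second formula follows. ∎

### 4.3. Proof of Theorem B

The natural map $\sigma^*\Omega_{\mathcal S}\otimes\mathcal E\to\Omega^{\rm an}$ commutes with $\Phi$. So its kernel is a $\Phi$-stable subspace of $N^\vee$. By Corollary 3.2.2 and §4.1, the $\Phi$-module $N^\vee$ is simple.

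Suppose the kernel is all of $N^\vee$. Then each $d\varphi_i$ lies in the span of the $dz_j$. This involves only finitely many relations (6). By Lemma 5.1.2, $\varphi$ is overconvergent along $\Delta$, contrary to Proposition 3.4.1.

Hence the map is injective. So the $\vartheta(x_i)$ are linearly independent, and the $x_i$ are algebraically independent over $\mathcal E^\dagger$.

Next suppose that all the $\Phi(m_i)$ are algebraic over $\mathcal E^\dagger$. By injectivity, the forms $\pi'^*dm_i$ and $\pi^*dm_i$ then have the same span along $\iota$. The forms
$$p^{-1}\pi'^*dm_i=m_i^{p-1}dm_i+da_i$$
vanish modulo $p^2$ on the $\partial/\partial y_j$. By §3.3, their matrix on the $\partial/\partial z_j$ is invertible over $A[[y]]$. So they are annihilated by vector fields
$$\xi_j=\partial/\partial y_j+p^2\sum_ic_{ij}\,\partial/\partial z_i,\qquad c_{ij}\in A[[y]].$$
Modulo $(p,y)$, the vectors $p^{-2}d\pi(\xi_j)$ are regular on $Z$. They are vertical on $Z\setminus\Delta$, hence on $Z$. By Proposition 3.2.1(3), their images under $dV$ form a basis. So $U$ is surjective along $\Delta$, a contradiction.

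Finally, take a nonzero algebraic function on the generic fibre of $\mathcal S_M$. Its pull-back by $\sigma$ is nonzero. After division by a power of $p$, it is a unit at some $k$-point of $Z\setminus\Delta$. So it does not vanish at the canonical lifting of that point. This proves the density statement. ∎

**Remark 4.3.1.** The argument with the $\xi_j$ shows that $d\pi\circ(d\pi')^{-1}$ does not preserve the vertical subbundle. For $r=0$ this conflicts with the assertion in [Wa, Thm. 2.4.1] that the Hodge subbundle is stable under Frobenius. We do not use that assertion. The main theorem of [Wa] is unaffected: the assertion serves there to show that $\sigma$ is Lagrangian, and this follows directly from (7) below.

### 4.4. Proof of Theorem C

Let $r=0$, and let $\omega^{\rm PGL}$ be Goldman's form on $\mathcal S$. Along $\iota$ we have
$$\pi^*\omega^{\rm PGL}=p\cdot\pi'^*\omega^{\rm PGL}.\tag{7}$$
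We recall the argument, which is that of [Wa, Prop. 2.3.1]. It suffices to consider tangent vectors divisible by $p$ at $W$-points. The tangent space of $\mathcal S$ is the first de Rham cohomology of the adjoint bundle. Under this identification, the images of such a vector under $d\pi'$ and $d\pi$ are the deformation classes of the crystals $P'$ and $\mathbb F^*P'$ [Wa, Prop. 4.6.1]. Renormalization has no effect after inverting $p$, so the second class is the Frobenius pull-back of the first. This pull-back respects the Killing form and cup products, and it multiplies the trace on $H^2$ by $p$. This proves (7).

In particular $\sigma^*\omega^{\rm PGL}=p\,\Phi^*\sigma^*\omega^{\rm PGL}$, so $\sigma$ is Lagrangian.

*Step 1: the module of relations.* Let $\mathcal D$ be the left ideal of $\mathcal E[\partial_1,\dots,\partial_n]$ consisting of the differential operators without constant term. By (1) and Lemma 4.2.1, there is a linear map, compatible with left multiplication by the $\partial_i$,
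$$\Xi:\mathcal D\to\mathcal C,\qquad\partial_{i_1}\cdots\partial_{i_j}\mapsto\vartheta(\partial_{i_1}\cdots\partial_{i_{j-1}}x_{i_j}).$$
We must show that $\Xi$ is injective.

Let $\Phi$ act semilinearly and multiplicatively on $\mathcal D$ by $\partial_i\mapsto\partial_i'$. Goldman's form pairs vertical vectors with tangent vectors of $\mathcal M$ by Serre duality [Wa, Prop. 1.5.1]. So, up to a fixed sign, $\Xi(\partial_i)$ is the conormal vector $\omega^{\rm PGL}(d\sigma(\partial_i),-)$. Now (7) gives $\Phi\,\Xi(\partial_i)=p^{-1}\Xi(\partial_i')$. By Lemma 4.2.1, we have $\Phi\,\Xi=p^{-1}\Xi\,\Phi$ on all of $\mathcal D$.

Hence $\ker\Xi$ is $\Phi$-stable. It is also defined over $L$ in the monomial basis, because the images of the monomials lie in $\Omega_L$.

*Step 2: the stable subspaces.* The forms $\alpha_i$ of §4.1 are closed, since $\Phi^*d\alpha_i=p\,d\alpha_i$ while $\Phi^*$ is divisible by $p^2$ on $2$-forms. So the dual vector fields commute. The span of their monomials of degree $j$ descends to a subspace $\mathcal D_j\subset\mathcal D$, and $\mathcal D=\bigoplus_{j\ge1}\mathcal D_j$.

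The module $(\mathcal D_j,p^j\Phi)$ is the unit-root module attached to $\operatorname{Sym}^j\mathbb L^\vee\otimes\mathbb Q_p$. By §4.1, the $\mathcal D_j$ are simple, and they have distinct slopes. So if $\ker\Xi\ne0$, it contains some $\mathcal D_j$, and $\mathcal D_j$ is defined over $L$ for the least such $j$. By §4.3, we have $j\ge2$.

*Step 3: the contradiction.* Let $\nabla^{\rm can}$ be the torsion-free flat connection for which the $\alpha_i$ are parallel. For $\xi=\sum c_i\partial_i$ with $c_i\in\mathbb Q$, the unique element of $\mathcal D_j$ with principal symbol $\xi^j$ is the $j$-th covariant derivative in the direction $\xi$:
$$\xi^j-\binom j2(\nabla^{\rm can}_\xi\xi)\,\xi^{j-2}+(\text{terms of order}\le j-2).$$
Its coefficients lie in $L$. Hence so do the Christoffel symbols of $\nabla^{\rm can}$. Taking the trace, we see that $d\log\gamma$ has coefficients in $L$.

Since $b\in L$, the closed integral form $d\tau$ therefore has slow coefficients. By (5), it satisfies $d\tau-\Phi^*d\tau=d\rho$. This contradicts Lemma 5.2.2, which applies with $i=p\nu-1$ by Lemma 3.3.1. So $\Xi$ is injective, and Theorem C follows. ∎

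## 5. Appendix (Laurent series)

We keep the notation of §§3.3–3.4.

### 5.1. Overconvergent series

We have $w_s(fg)\ge w_s(f)+w_s(g)$, and each condition $w_s\ge c$ is preserved by $p$-adic limits. If $f$ is overconvergent, concavity gives $\liminf_{s\to0}w_s(f)\ge w_0(f)$.

A unit of $\mathcal O$ can be written as $f_0(1+f_1)$, with $f_0\in\Lambda((t))^\times$ and $f_1\in p\mathcal O$. The geometric series then shows that the overconvergent elements of $\mathcal O[1/p]$ form a field.

**Lemma 5.1.1.** *If $w_s(\varepsilon_i)\ge ps$ for all $i$, then $w_{ps}(f)\ge w_s(\Phi f)$ for every $f\in\mathcal O$.*

*Proof.* Formula (4) gives the opposite inequality for every element of $\mathcal O$. Suppose $w_s(\Phi f)\ge c$. Remove from $f$ all terms with $w_{ps}\ge c$. By the opposite inequality, we still have $w_s(\Phi f)\ge c$.

Suppose something remains, and let $p^N$ be the exact power of $p$ dividing it. Let $t^i$ be the lowest power occurring in $f/p^N$ modulo $p$. Then $N+ips<c$. The coefficient of $t^{pi}$ in $\Phi f$ has valuation exactly $N$. So $w_s(\Phi f)<c$, a contradiction. ∎

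**Lemma 5.1.2.** *Let $Y\in(p\mathcal O)^N$, and let $I\subset A[[T_1,\dots,T_N]]$ be the ideal of series vanishing at $Y$. Suppose that $dT_l$ lies in the span of the $T$-gradients at $Y$ of the elements of $I$. Then $Y_l$ is overconvergent.*

*Proof.* Choose $G_1,\dots,G_e\in I$ whose gradients form a basis of this span. After renumbering, their Jacobian minor $\delta$ in $T_1,\dots,T_e$ is nonzero at $Y$. Near $Y$, the equations $G=0$ define an analytic manifold over the complete field $\mathcal O[1/p]$, with coordinates $T_{e+1},\dots,T_N$.

By Cramer's rule, its coordinate vector fields have the form $D_j/\delta$, where the $D_j$ are derivations of $A[[T]]$. The choice of the $G_i$ implies $D_jI\subset I$. The hypothesis gives $D_jT_l\in I$. So all derivatives of positive order of $T_l$ on the manifold vanish at $Y$. Hence $T_l$ is constant near $Y$.

We may therefore move $Y$ on the manifold, without changing $Y_l$, so that $Y_{e+1},\dots,Y_N\in\Lambda((t))$. Approximate the first $e$ entries closely by elements of $p\Lambda((t))$, and call the resulting vector $Y^0$. Let $\mathbf J$ be the Jacobian matrix of $G$ in these entries at $Y^0$. The correction $u=Y-Y^0$ is a fixed point of
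$$u\mapsto-\mathbf J^{-1}\big(G(Y^0)+E(u)\big),$$
where $E$ consists of the terms of degree at least two.

Fix $c>0$ with $w_0(\mathbf J^{-1})>-c$ for all close approximations. Take $Y^0$ close enough, and then $s$ small enough. For both $w=w_0$ and $w=w_s$ we then have $w(\mathbf J^{-1})\ge-c$ and $w(G(Y^0))\ge2c+1$, and the coefficients of $E$ have $w\ge0$. So the map is a $p$-adic contraction of $\{w_0\ge c+1\}$, and it preserves the closed subset where also $w_s\ge c+1$. Its unique fixed point is therefore overconvergent. ∎

### 5.2. Slow series

**Lemma 5.2.1.** *The slow elements form a henselian discrete valuation ring with uniformizer $p$. This ring is stable under the $\partial/\partial t_i$, and under substitution of elements of its maximal ideal into power series over $\Lambda[[t]]$. If the $\varepsilon_i$ are slow, it is stable under $\Phi$.*

*Proof.* Stability under sums, products, derivatives and exact division by $p$ is clear. For a fixed integer $c$, consider the series $\sum p^jf_j$ with $f_0\in\Lambda[[t]]$ and $f_j\in t^{-c(p-1)^j}\Lambda[[t]]$ for $j\ge1$. They form a $p$-adically closed ring. This gives the assertion about substitution.

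Inverses of units, and the roots in Hensel's lemma, are obtained by such substitutions. The last assertion follows from (4), by grouping each loss of $t^{-p}$ with a factor $\varepsilon_1$. ∎

**Lemma 5.2.2.** *Let $i>0$ be prime to $p$. Let $\rho\in\mathcal O$ have a unit coefficient of $t^{-i}$, and a pole of order less than $pi$ modulo $p$. Suppose that a closed form $\varpi\in\bigoplus_j\mathcal O\,dt_j$ satisfies $\varpi-\Phi^*\varpi=d\rho$. Then its $dt$-coefficient is not slow.*

*Proof.* Since $\varpi$ is closed, Taylor's formula gives
$$\Phi^*\varpi-\Phi_0^*\varpi=d\sum_{|I|\ge1}\Phi_0(\varpi_I)\,\varepsilon^I/I!,$$
where $\varpi_I\in\mathcal O$ is the $I$-th derivative of a formal primitive of $\varpi$. The sum lies in $p\mathcal O$. So we may replace $\Phi$ by $\Phi_0$ without changing $\rho$ modulo $p$.

Let $c_N$ be the coefficient of $t^{-ip^N}dt/t$ in $\varpi$, and let $\rho_N$ be the coefficient of $t^{-ip^N}$ in $\rho$. Then
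$$c_0=-i\rho_0,\qquad c_N=p\,\Phi_0(c_{N-1})-ip^N\rho_N\quad(N\ge1).$$
Here $\rho_0$ is a unit, and $p$ divides $\rho_N$ for $N\ge1$. By induction, $c_N$ has valuation exactly $N$. So the pole modulo $p^{N+1}$ has order at least $ip^N$, which is not $O((p-1)^N)$. ∎

## References

[Ax] J. Ax, On Schanuel's conjectures, *Ann. of Math.* 93 (1971).

[BW] I. Bouw, S. Wewers, Indigenous bundles with nilpotent $p$-curvature, *Int. Math. Res. Not.* (2006); arXiv:math/0505275.

[CGJ] R. Coleman, F. Gouvêa, N. Jochnowitz, $E_2$, $\Theta$, and overconvergence, *Int. Math. Res. Not.* (1995).

[Dw] B. Dwork, $p$-adic cycles, *Publ. Math. IHÉS* 37 (1969).

[DS] B. Dwork, S. Sperber, Logarithmic decay and overconvergence of the unit root and associated zeta functions, *Ann. Sci. École Norm. Sup.* 24 (1991).

[Ek] T. Ekedahl, The action of monodromy on torsion points of Jacobians, in *Arithmetic algebraic geometry (Texel, 1989)*, Birkhäuser, 1991.

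[FC] G. Faltings, C.-L. Chai, *Degeneration of abelian varieties*, Springer, 1990.

[HS] C. Hardouin, M. Singer, Differential Galois theory of linear difference equations, *Math. Ann.* 342 (2008).

[Ig] J. Igusa, On the algebraic theory of elliptic modular functions, *J. Math. Soc. Japan* 20 (1968).

[Ka] N. Katz, $p$-adic properties of modular schemes and modular forms, in *Lecture Notes in Math.* 350, Springer, 1973.

[KM] J. Kramer-Miller, The monodromy of $F$-isocrystals with log-decay, arXiv:1612.01164.

[Mz] S. Mochizuki, A theory of ordinary $p$-adic curves, *Publ. RIMS* 32 (1996).

[Se] J.-P. Serre, *Abelian $\ell$-adic representations and elliptic curves*, Benjamin, 1968.

[Wa] Y. Wakabayashi, Symplectic geometry of $p$-adic Teichmüller uniformization for ordinary nilpotent indigenous bundles, arXiv:1905.03368. Numbering refers to the arXiv text.
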